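\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cp}{\mathbf{P}}
\newcommand{\rat}{\dashrightarrow}
\newcommand{\ol}{\overline}
\newcommand{\nun}{\mathrm{nu}}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\pic}{Pic}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Def}{Def}

\title{Invariant subvarieties and finite covers for birational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We classify the periodic subvarieties of any product of birational surface
maps with dynamical degrees greater than one. Unless one of the maps comes
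from a torus or an abelian surface, only finitely many of them, up to
iteration, dominate every factor. The main step is to show that a birational
map has a finite universal cover exactly when none of its covers is
semiconjugate to an automorphism of a torus or an abelian variety. We prove
this in dimension at most three, and in every dimension for primitive maps
whose first dynamical degree is not a unit. The remaining cases are reduced
to two standard statements of birational geometry.
\end{abstract}
\maketitle

\section{Introduction}
\label{intro}
It has been known since the work of Julia and Ritt that a nonlinear
polynomial in one variable commutes with very few others, unless it is
essentially a power or a Chebyshev polynomial. Medvedev and Scanlon \cite{MS}
extended this to a description of all the invariant subvarieties of a product
$f_1\times\dots\times f_r$ of polynomials, and Pakovich \cite{Pak} described
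the invariant curves for pairs of rational functions. In this paper we solve
the corresponding problem for birational maps of surfaces, and for a large
class of birational maps in higher dimension. For $r=1$ on a surface, the
problem is that of invariant curves, which were classified by Diller, Jackson
and Sommese \cite{DJS}.

Two things make the birational problem different. First, the one variable
theory works by decomposing $f_i$ into branched coverings of smaller degree,
and this has no counterpart for maps of topological degree one.

Second, the objects that one must control instead are not constrained by the
geometry of invariant curves alone. An invariant surface in a product of two
surfaces is typically a branched cover of each, to which both maps lift. So
one needs to know all covers to which a given map lifts. Such a cover may be
branched along invariant curves, and \cite{DJS} bounds the genus of these but
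not their number. For instance, let $P$ be a polynomial of degree $k\ge2$ with
simple roots $a_i$. The H\'enon map $(x,z)\mapsto(x+z,z+P(x+z))$ fixes the
points $(a_i,0)$. In the coordinates $(x,z/P(x))$ it therefore preserves $k$
parallel lines, whose complement has a free fundamental group of rank $k$.

Call a dominant, generically finite map $\pi:Y\rat X$ a \emph{cover} of the
birational map $f:X\rat X$ if some iterate of $f$ lifts to a birational
self-map of $Y$. All varieties here are irreducible and complex. A cover
$\hat X\rat X$ is \emph{universal} if it factors through every other one. In
that case $f$ itself lifts to a map $\hat f$ of $\hat X$. An \emph{affine map}
is an automorphism of the variety underlying an algebraic torus or an abelian
variety of positive dimension. We call $f$ \emph{exceptional} if some iterate
lifts to an affine map on some cover. A \emph{virtual conjugacy} from $f$ to
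$g$ is a birational map $u$ with $u\circ f^m=g^m\circ u$ for some $m\ge1$.
Finally, a subvariety is \emph{periodic} if some iterate is a local
isomorphism at its generic point and maps it to itself. Our first main result
is

\begin{thm}
\label{mainthm}
Let $f_i:X_i\rat X_i$, $1\le i\le r$, be birational maps of projective
surfaces with first dynamical degrees $\lambda_1(f_i)>1$. Each $f_i$ is either
exceptional or has a universal cover $\pi_i:\hat X_i\rat X_i$.

Let $Z\subset X_1\times\dots\times X_r$ be periodic for
$f_1\times\dots\times f_r$ and dominate every $X_i$. Then there is a partition
$\{1,\dots,r\}=I_0\sqcup\dots\sqcup I_s$, with $I_0$ the set of exceptional
indices, such that $Z=Z_0\times\dots\times Z_s$, where
$Z_k\subset\prod_{i\in I_k}X_i$ is as follows.
\begin{itemize}
\item $Z_0$ is the image of a translate of an algebraic subgroup in a product
of tori and abelian varieties covering the $X_i$, $i\in I_0$.
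\item For $k\ge1$ and $j\in I_k$, the variety $Z_k$ is the image of $\hat X_j$
under a map $(\pi_i\circ u_i)_{i\in I_k}$, where each $u_i$ is a virtual
conjugacy from $\hat f_j$ to $\hat f_i$.
\end{itemize}
If no $f_i$ is exceptional, then there are only finitely many such $Z$ up to
the action of the maps $f_1^{k_1}\times\dots\times f_r^{k_r}$, $k_i\in\Z$.
\end{thm}

Conversely, every product of this form is periodic, provided that the
translate is. A periodic subvariety that fails to dominate some of the $X_i$
is the product of one as above with a subvariety of a product of periodic
points and curves (Theorem \ref{splitthm}). So the classification is complete.

The existence of the universal cover has nothing to do with degree growth. By
a \emph{factor} of $f$ we mean a birational map onto which a lift of an iterate
of $f$ is semiconjugated by a dominant rational map. Let $\Pi(f)$ be the
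inverse limit of the deck groups of all Galois covers of $f$. It is finite
exactly when $f$ has a universal cover. In Section \ref{covers} we prove

\begin{thm}
\label{mainthm2}
Let $f$ be a birational self-map of a projective variety of dimension at most
three or, more generally, an admissible birational map in any dimension.
\begin{itemize}
\item $f$ has a universal cover if and only if none of its factors is affine.
\item If $f$ has no non-constant invariant rational function, then $\Pi(f)$ has
an open subgroup that is nilpotent of class at most two.
\end{itemize}
\end{thm}

\emph{Admissible} means that two statements hold in the largest dimension $d$
of a non-uniruled factor of $f$: good minimal models exist, and varieties of
Kodaira dimension zero have virtually abelian fundamental groups. Both are
established for $d\le3$. In particular, a primitive map in any dimension is
admissible if $\lambda_1(f)$ is not an algebraic unit (Proposition
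\ref{nonunit}). Proofs of both statements for all $d$ have been announced
\cite{OAI}, and granting them every birational map is admissible. We do not
use those preprints.

Call $f$ \emph{simple} if $\lambda_1(f)>1$ and $f$ has no factor of dimension
strictly between $0$ and $\dim X$. Surface maps with $\lambda_1>1$ and
threefold maps with $\lambda_1\ne\lambda_2$ are simple. Up to covers, every
primitive map with $\lambda_1>1$ is a product of simple ones (Proposition
\ref{primitive}).

\begin{thm}
\label{mainthm3}
Apart from its last sentence, Theorem \ref{mainthm} holds for admissible simple
maps $f_i$ on varieties of arbitrary dimensions.
\end{thm}

Several of our ingredients are known in other forms. That invariant
subvarieties of products are governed by pairwise correspondences, except in
the presence of a group, is the principle behind the trichotomy of Chatzidakis
and Hrushovski \cite{CH1,CH2}. It is the starting point of \cite{MS}; see also
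Xie \cite{Xie} for products of endomorphisms. We give geometric proofs of the
cases we need, using the jet method of Pillay and Ziegler \cite{PZ}. The
description of $Z_0$ is a case of results of Hrushovski \cite{Hr} and Pink and
Roessler \cite{PR}. The trichotomy does not say what the correspondences are or
bound their degrees. That is what Theorem \ref{mainthm2} supplies, taking the
place of Ritt's theory in \cite{MS}.

In difference algebra, the union of all covers is the core of the algebraic
closure of the function field \cite{Bab}. Our use of canonical fibrations
follows Nakayama and Zhang \cite{NZ}, and the Jordan property was applied to
fundamental groups in \cite{BFMS}. The second part of Theorem \ref{mainthm2}
is a dynamical analogue of nilpotency results for special quasi-projective
varieties \cite{CDY,JL}.

The paper is organized as follows. Section \ref{background} translates the
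definitions into the language of fields and states the results we quote.
Section \ref{covers} contains the proof of Theorem \ref{mainthm2}. Its central
point is that the Jordan property reduces the problem to abelian covers, and
that infinitely many abelian covers force an invariant lattice of rational
functions. Section \ref{subvarieties} contains the proof of Theorem
\ref{mainthm3}. Section \ref{number} returns to surfaces and completes the
proof of Theorem \ref{mainthm}.

\section{Background}
\label{background}
\subsection{Periodic fields}
Let $\Omega\supset\C$ be an algebraically closed field, with an automorphism
$\sigma$ that is the identity on $\C$. A \emph{periodic field} is a subfield
$K\subset\Omega$, finitely generated over $\C$, such that $\sigma^mK=K$ for
some $m\ge1$. We freely replace $\sigma$ by a power, so that any finitely many
periodic fields are $\sigma$-stable. Then $\sigma|K=f^*$ for a birational
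self-map $f$ of any model $X$ of $K$. Every birational map arises in this way,
and we apply the same adjectives to $K$ as to $f$. We write $\ol K$ for the
algebraic closure of $K$ in $\Omega$.

\begin{lem}
\label{coverlem}
Let $L\subset\ol K$ be a finite extension of $K$.
\begin{itemize}
\item If $\sigma^m|K$ extends to an automorphism $\tau$ of $L$, then every field
between $K$ and the Galois closure of $L$ is periodic. Moreover
$\tau^k=\sigma^{mk}|L$ for some $k\ge1$.
\item Suppose that $L$ is \'etale over a smooth model $U$ of $K$, and that either
$U$ is projective or $f$ is an automorphism of $U$. Then $L$ is periodic.
\end{itemize}
\end{lem}

\begin{proof}
Extend $\tau$ to $\ol K$. It preserves the Galois closure $L'$ and differs from
$\sigma^m$ by an element of $\gal(\ol K/K)$. So $\sigma^m$ preserves $L'$,
permutes its finitely many intermediate fields, and normalizes the finite group
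$\gal(L'/K)$. This gives the first item. In the second, $\sigma$ permutes the
finitely many extensions of given degree that are \'etale over $U$. For
projective $U$, this is the birational invariance of $\pi_1$.
\end{proof}

Thus the covers of $f$ are the periodic finite extensions of $K$. Their union
$\hat K$ is a $\sigma$-stable Galois extension of $K$ with group $\Pi(f)$. The
factors of $f$ are the periodic subfields of $\ol K$, and $\hat K$ is also the
union of these. In particular, \emph{$\hat K$ depends only on $\ol K$}. The map
$f$ is \emph{primitive} if $K$ is finite over each of its periodic subfields
other than $\C$.

A \emph{first integral} is an element of $\ol K-\C$ fixed by a power of
$\sigma$. If there is one, then $f$ has a non-constant invariant function:
take a non-constant coefficient of its minimal polynomial, and then a symmetric
function of the orbit of that coefficient.

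Fields are called \emph{independent} if they are algebraically independent over
$\C$. A tensor product of fields over an algebraically closed field is a
domain. Hence we may always enlarge $(\Omega,\sigma)$ so that it contains a new
copy of a given periodic extension of $K$, algebraically independent over $K$
from the fields already under consideration.

\subsection{Dynamical degrees}
Let $\lambda_0(f),\dots,\lambda_n(f)$ be the dynamical degrees of $f$. If
$f^*=\sigma^m|K$, we set $h(K)=\frac1m\log\max_p\lambda_p(f)$. By
log-concavity, $h(K)>0$ if and only if $\lambda_1(f)>1$. When $\pi$
semiconjugates $f$ to $g$, the product formula of Dinh and Nguy\^en \cite{DN}
states that
$$
\lambda_p(f)=\max_j\lambda_j(g)\,\lambda_{p-j}(f|\pi),
$$
where the relative degrees $\lambda_q(f|\pi)$ measure degree growth along a
general fiber. It has the following consequences for periodic fields.
\begin{itemize}
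\item[(D1)] If $F\subset K$, then $h(F)\le h(K)$, with equality if $K/F$ is
finite.
\item[(D2)] If $F$ and $K$ are independent, then $h(FK)=h(F)+h(K)$.
\item[(D3)] If $v\in\cp^N(\Omega)$ satisfies $\sigma v=Av$ with
$A\in\mathrm{PGL}_{N+1}(F)$, then $h(F(v))=h(F)$.
\end{itemize}
Indeed, in (D3) all iterates are linear on fibers, so the relative degrees are
$1$. The formula also shows that a birational surface map with a
one-dimensional factor has $\lambda_1=1$, and that a birational threefold map
with a factor of dimension one or two has $\lambda_1=\lambda_2$ (cf.\
\cite{OT}). This justifies the examples of simple maps given above. Note that a
simple map has dimension at least two.

\subsection{Birational geometry}
We will use the following results.

\begin{thm}[{\cite{Ca1}; see \cite[Corollary 1.3]{BMT}}]
\label{cantat}
A dominant rational self-map with no non-constant invariant function has only
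finitely many hypersurfaces that are equal to their own proper transforms.
\end{thm}

\begin{thm}[{\cite[IV.5]{Ko}, \cite{GHS}}]
\label{mrc}
Every function field $L$ over $\C$ has a largest subfield $F=L^{\nun}\supset\C$
whose models are not uniruled. It is algebraically closed in $L$, and $L\ol F$
is the function field of a rationally connected variety over $\ol F$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.8]{PS1}, \cite{Bir}}]
\label{jordan}
There is a constant $J(n)$ such that every finite group of birational maps of
a rationally connected variety of dimension $n$, over a field of characteristic
zero, has an abelian subgroup of index at most $J(n)$.
\end{thm}

\begin{thm}[{\cite[Theorem 1.1]{GKP}}]
\label{gkp}
Let $S$ be a klt variety, and let $S\leftarrow S_1\leftarrow S_2\leftarrow\cdots$
be finite surjective morphisms of normal varieties, \'etale in codimension one,
with each $S_i$ Galois over $S$. Then all but finitely many of the morphisms
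are \'etale.
\end{thm}

The next lemma restates results of Iitaka.

\begin{lem}
\label{coset}
Let $a$ be an automorphism of the variety underlying a product $G$ of a torus
and an abelian variety. Let $V\subset G$ be a subvariety with $a(V)=V$, and
let $H$ be the identity component of its stabilizer under translation. Then $a$
descends to $G/H$, and some iterate fixes $V/H$ pointwise. In particular, if
$a|V$ has no first integral, then $V$ is a translate of $H$.
\end{lem}

\begin{proof}
The map $a$ is a group automorphism followed by a translation, and the group
automorphism preserves $H$. Since $V/H$ has finite stabilizer, it is of
logarithmic general type \cite{Ii1}. So its automorphism group is finite
\cite[Chapter 11]{Ii2}.
\end{proof}

Finally, let $(\mathrm H_d)$ denote the following pair of statements.
\begin{itemize}
\item Every $\Q$-factorial projective klt pair $(S,\Delta)$ of dimension $d$,
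with $\Delta$ rational and $K_S+\Delta$ pseudoeffective, has a good minimal
model.
\item Every smooth projective variety of dimension $d$ and Kodaira dimension
zero has virtually abelian fundamental group.
\end{itemize}
For $d\le3$, the first is the log minimal model program together with log
abundance \cite{KMM}. The second is classical for $d\le2$ and is proved in
\cite{NS} for $d=3$; see also \cite{CC}. Let $d(f)$ be the largest dimension of
a non-uniruled factor of $f$, a point counting as non-uniruled. We say that $f$
is \emph{admissible} if $(\mathrm H_{d(f)})$ holds.

\section{Finite covers}
\label{covers}
Throughout this section, $K$ is the periodic field of a birational map $f$. We
begin by showing that all covers share one branch locus.

\begin{lem}
\label{branch}
Suppose that $K$ has no first integral, and let $X$ be a normal model of $K$.
Then only finitely many prime divisors of $X$ ramify in $\hat K$.
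\end{lem}

\begin{proof}
Two models differ by finitely many divisors, so we may take $X$ smooth and
projective. Suppose that $D$ ramifies in a cover $L$. Replacing $L$ by the
compositum of its finitely many translates, we have $\sigma L=L$. The rule
$D'\mapsto f(D')$ is injective on the prime divisors not contracted by $f$, and
such a $D'$ ramifies in $L$ if and only if $f(D')$ does. Only finitely many
divisors ramify in $L$, so the full orbit of $D$ under this partially defined
injection is finite. It is therefore either a cycle or a finite chain ending in
a contracted divisor. There are finitely many such chains because $f$ contracts
finitely many divisors, and finitely many cycles by Theorem \ref{cantat}.
\end{proof}

\begin{prop}
\label{nonuniruled}
Let $F$ be a non-uniruled periodic field of dimension $d$ with no first
integral, and assume $(\mathrm H_d)$. Then every sufficiently large cover $F_1$
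of $F$ satisfies $\gal(\hat F/F_1)\cong\hat\Z^{2q}$, where $q$ is the
irregularity of $F_1$.
\end{prop}

\begin{proof}
Every cover of $F$ is non-uniruled. So its canonical class is pseudoeffective
\cite{BDPP}, and its Kodaira dimension is non-negative by $(\mathrm H_d)$.
Birational maps act on each space of pluricanonical forms through a finite
group \cite[Theorem 14.10]{Ue}. As there is no first integral, the ratio of
two such forms is constant. Hence every cover has Kodaira dimension zero.

Let $S$ be a good minimal model of $F$. It is $\Q$-factorial and terminal, and
$K_S\sim_\Q0$. Let $B$ be the sum of the finitely many prime divisors of $S$
that ramify in $\hat F$. Choose a Galois cover in which they all ramify, and a
smooth projective model $W$ of it with a morphism $p:W\to S$. Write
$K_W=p^*K_S+R$. If a prime divisor $E\subset W$ lies, with ramification index
$e$, above a divisor $E_0$ over $S$ of discrepancy $a$, then its coefficient in
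$R$ is $e(a+1)-1\ge0$. This is positive if $E_0$ is exceptional over $S$,
because then $a>0$. It is also positive if $E_0\subset B$, because the cover is
Galois and so $e>1$. Thus the support of $R$ contains that of $p^*B$, and
$$
\kappa(S,B)=\kappa(W,p^*B)\le\kappa(W,R)=\kappa(W)=0 .
$$
For small rational $\epsilon>0$, let $(S',\epsilon B')$ be a good minimal model
of the klt pair $(S,\epsilon B)$. The effective divisor
$\epsilon B'\sim_\Q K_{S'}+\epsilon B'$ is semiample with Iitaka dimension
zero, so $B'=0$. Hence $S'$ is klt, and each of its prime divisors is a divisor
of $S$ that is not contained in $B$.

All covers of $F$ are therefore \'etale in codimension one over $S'$. By
Theorem \ref{gkp}, there is a Galois cover $F_0$ such that all larger covers
are \'etale over the normalization of $S'$ in $F_0$, and hence over a
resolution $W_0$ of it. Conversely, all finite \'etale covers of $W_0$ are
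periodic by Lemma \ref{coverlem}. So $\gal(\hat F/F_0)$ is the profinite
completion of $\pi_1(W_0)$. By $(\mathrm H_d)$, every sufficiently large finite
\'etale cover of $W_0$ has free abelian fundamental group, whose rank is then
twice its irregularity.
\end{proof}

\begin{prop}
\label{twostep}
Suppose that $K$ is admissible and has no first integral. Then there is a cover
$L$ such that, with $F=L^{\nun}$ and $q$ the irregularity of $F$,
\begin{itemize}
\item $\gal(\hat F/F)\cong\hat\Z^{2q}$; and
\item the group $N=\gal(\hat K/L\hat F)=\gal(\hat K\ol F/L\ol F)$ is abelian.
\end{itemize}
\end{prop}

\begin{proof}
For any cover $L$, the field $F=L^{\nun}$ is periodic because it is canonically
defined. Choose $L$ so that $F$ has the largest possible dimension $d(f)$. Then
$(L')^{\nun}=L'\cap\ol F$ for every larger cover $L'$, and so
$\hat K\cap\ol F=\hat F$. Since $F$ is algebraically closed in $L$, each field
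between $L$ and $L\ol F$ is generated over $L$ by its intersection with
$\ol F$. Hence $\hat K\cap L\ol F=L\hat F$, and the two descriptions of $N$
agree.

Now $N$ is the inverse limit of the finite groups $\gal(L'\ol F/L\ol F)$, where
$L'$ runs over the Galois covers of $L$. By Theorem \ref{mrc}, each of these
acts faithfully on a rationally connected variety over $\ol F$ of dimension
$\trdeg K-d(f)$. By Theorem \ref{jordan}, each has an abelian subgroup of
index at most $J$, with $J$ independent of $L'$. The sets of such subgroups are
finite and non-empty, and they form an inverse system under taking images. An
element of the inverse limit is an open abelian subgroup of $N$.

Enlarging $L$ leaves $\hat F$ unchanged and replaces $N$ by an arbitrarily
small open subgroup. So we can arrange both that $N$ is abelian and that $F$ is
large enough for Proposition \ref{nonuniruled}.
\end{proof}

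\begin{thm}
\label{dichotomy}
An admissible map has a universal cover if and only if it has no affine factor.
\end{thm}

\begin{proof}
If $\C(G)$ is an affine factor, then by Lemma \ref{coverlem} all the isogenies
$[m]:G\to G$ give subfields of $\hat K$. So $\hat K$ contains an infinite
algebraic extension of $\C(G)$ and is not finitely generated.

Suppose now that there is no affine factor. Then there is no first integral,
since one would give the identity map of $\C^*$ as a factor. Furthermore,
every factor has irregularity zero. Indeed, a birational self-map induces an
automorphism of the Albanese variety that preserves the Albanese image. By
Lemma \ref{coset} this image is a translate of an abelian subvariety, so it
must be a point.

Let $L$ and $F$ be as in Proposition \ref{twostep}. Since $q=0$, we have
$\hat F=F$, so $\hat K/L$ is abelian. We must show that it is finite. A smooth
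projective model of $L$ has irregularity zero and hence finitely generated
Picard group. By Lemma \ref{branch}, it has a non-empty open subset $U$ with
$\pic U=0$ over which all covers are \'etale. Put
$$
\Lambda=L^*/\C^*,\qquad M=\mathcal O(U)^*/\C^*\subset\Lambda .
$$
Then $M$ is finitely generated, and $\Lambda/M$ is the free abelian group of
divisors on $U$. Note that $\sigma$ acts on $\Lambda$ but need not preserve
$M$.

Kummer theory identifies the character group of $\gal(\hat K/L)$ with
$$
A=\{\varphi\otimes\tfrac1m:\varphi^{1/m}\in\hat K\}\subset\Lambda\otimes\Q/\Z .
$$
If $\varphi^{1/m}\in\hat K$, then the divisor of $\varphi$ on $U$ is divisible
by $m$. So $A\subset M\otimes\Q/\Z$. Since $A$ is $\sigma$-stable, we get
\begin{equation}
\label{kummer}
A\subset(\sigma^jM)\otimes\Q/\Z\qquad\text{for all }j\in\Z .
\end{equation}
The groups $M_k=\bigcap_{|j|\le k}\sigma^jM$ are saturated in $M$ and decrease
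with $k$. For large $k$, they are therefore all equal to one $\sigma$-stable
group $M_\infty$.

We claim that $M_\infty=0$. Otherwise, let $\varphi_1,\dots,\varphi_t\in L^*$
represent a basis. Then $\sigma\varphi_i=c_i\prod_j\varphi_j^{a_{ij}}$ with
$c_i\in\C^*$ and $(a_{ij})\in\mathrm{GL}_t(\Z)$. So the $\varphi_i$ define a
non-constant map to $(\C^*)^t$ that is equivariant for an automorphism of the
target. By Lemma \ref{coset}, the closure of its image is a translate of a
subtorus. This is an affine factor, contrary to assumption.

Hence for large $k$ the map
$$
M\longrightarrow\bigoplus_{|j|\le k}\Lambda/\sigma^jM
$$
is an injection of a finitely generated group into a free abelian group. After
tensoring with $\Q/\Z$ it has finite kernel. This kernel contains $A$ by
\eqref{kummer}, so $A$ is finite.
\end{proof}

\begin{thm}
\label{nilpotent}
If $f$ is admissible and has no first integral, then $\Pi(f)$ has an open
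subgroup that is nilpotent of class at most two.
\end{thm}

\begin{proof}
Let $L,F,N$ be as in Proposition \ref{twostep}. A smooth projective rationally
connected variety has finitely generated Picard group. By Lemma \ref{branch},
we can thus choose a smooth variety $U$ over $F$, with function field $L$, such
that all covers are \'etale over $U$ and $\pic U_{\ol F}=0$. Every character of
$N$ then has the form
$$
\chi_{\varphi,m}(\nu)=\nu(\varphi^{1/m})/\varphi^{1/m},\qquad
\varphi\in\mathcal O(U_{\ol F})^* .
$$
It depends only on $m$ and the class of $\varphi$ in the finitely generated
group $\mathcal O(U_{\ol F})^*/\ol F^*$. Choose generators of this group
defined over a finite extension $F'$ of $F$. For $\gamma\in\gal(\ol K/LF')$ we
have, since $\gamma$ fixes all roots of unity,
$$
\chi_{\varphi,m}(\gamma\nu\gamma^{-1})=\chi_{\gamma^{-1}\varphi,m}(\nu)
=\chi_{\varphi,m}(\nu).
$$
So the image of $\gal(\ol K/LF')$ in $\Pi(f)$ is an open subgroup that
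centralizes $N$. Its commutator subgroup lies in $N$, because $\gal(\hat F/F)$
is abelian.
\end{proof}

This completes the proof of Theorem \ref{mainthm2}. We record a consequence
that does not require the maps to be simple.

\begin{cor}
\label{corresp}
Let $f:X\rat X$ be admissible with no affine factor, and let $g:Y\rat Y$ be
birational.
\begin{itemize}
\item If $Z\subset X\times Y$ is periodic and both its projections are dominant
and generically finite, then $g$ has a universal cover, and $Z$ is the image of
the graph of a virtual conjugacy from $\hat f$ to $\hat g$.
\item A dominant rational map that commutes with an iterate of $f$ is
birational.
\end{itemize}
\end{cor}

\begin{proof}
The subfields $K=\C(X)$ and $K'=\C(Y)$ of $\C(Z)$ have the same algebraic
closure, so $\hat K=\hat K'$. By Lemma \ref{coverlem}, this equality is a
virtual conjugacy. If $\psi$ commutes with an iterate of $f$, then $K$ is a
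cover of the isomorphic periodic field $\psi^*K$. Hence
$[\hat K:\psi^*K]=[\hat K:K]<\infty$, and $\psi^*K=K$.
\end{proof}

\begin{prop}
\label{nonunit}
If $f$ is primitive and $\lambda_1(f)$ is not an algebraic unit, then $d(f)=0$.
In particular, $f$ is admissible.
\end{prop}

\begin{proof}
Otherwise $L^{\nun}\ne\C$ for some Galois cover $L$. This field is stable under
$\gal(L/K)$, so it is finite over the periodic field $L^{\nun}\cap K$.
Primitivity gives $L^{\nun}=L$. By \cite[Lemma 4.4, Corollary 4.7]{PS2}, a
non-uniruled field has a $\Q$-factorial projective model on which every
birational self-map is an isomorphism in codimension one. So a power of
$\lambda_1(f)$ is the spectral radius of an automorphism of the lattice of Weil
divisors modulo numerical equivalence, and is therefore a unit.
\end{proof}

\begin{eg}
\label{henon}
A H\'enon map has no periodic curve in $\C^2$ \cite{BS}. Its covers are
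therefore \'etale over $\C^2$, so it is its own universal cover. The H\'enon map
$(x,y)\mapsto(y,x+y^{m+1})$ commutes with scalar multiplication by $m$th roots
of unity. The map $f$ that it induces on the quotient surface has
$\Pi(f)=\Z/m\Z$. Thus the degree of the universal cover is not bounded in terms
of the dimension.
\end{eg}

\section{Invariant subvarieties}
\label{subvarieties}
A periodic subvariety of a product that dominates each of its factors amounts
to an embedding of their function fields into a common $(\Omega,\sigma)$. We
therefore study how periodic fields can sit relative to one another.

Let $K=\C(X)$ and $E$ be periodic. The inclusion $K\subset\Omega$ is a point
$x\in X(\Omega)$, generic over $\C$, with $\sigma x=f(x)$. The \emph{locus} of
$x$ over $E$ is the smallest $\ol E$-subvariety $V$ containing $x$. Its
dimension is $\trdeg(KE/E)$. Let $\Def(K/E)\subset\ol E$ be the field of
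definition of $V$ over $\C$. It does not depend on the model $X$, and it equals
$\C$ exactly when $K$ and $E$ are independent. It is periodic, since
$V^\sigma=f(V)$ has the same field of definition as $V$.

\begin{lem}
\label{jets}
Let $D=\Def(K/E)$. Then $h(FD)=h(F)$ for every periodic field $F\supset K$.
\end{lem}

\begin{proof}
We follow \cite{PZ}. Let $Y$ be the closure over $\C$ of the Chow point of $V$,
and let $Z\subset X\times Y$ be the corresponding family. Then $\C(Y)=D$ and
$\C(Z)=KD$. The general fibers $Z_y$ are irreducible and pairwise distinct,
and $f(Z_y)=Z_{g(y)}$, where $g^*=\sigma|D$. Let $Z^\circ\subset Z$ be the open
set of pairs $(x,y)$ for which $y$ is general in this sense and both $X$ and
$Z_y$ are smooth at $x$. Sending $(x,y)$ to the image of the ideal of $Z_y$ in
$\mathcal O_{X,x}/\mathfrak m_x^{k+1}$ defines a morphism $j_k$ from $Z^\circ$
to a Grassmann bundle over $X$.

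The function fields of the images of the $j_k$ form an increasing sequence of
subfields of $KD$, so they are all equal from some index $l$ on. Hence every
$j_k$ is constant on a very general fiber of $j_l$. An irreducible subvariety
is determined by its formal germ at a point, so such a fiber is a single point.
Thus $j_l$ is birational onto its image. Since $f$ acts linearly on jets,
Pl\"ucker coordinates give $KD=K(v)$ with $\sigma v=Av$ and
$A\in\mathrm{PGL}_{N+1}(K)$. Now $FD=F(v)$, and (D3) applies.
\end{proof}

\begin{prop}
\label{minimal}
Let $K$ be simple and $E$ periodic. Then either $K$ and $E$ are independent, or
$K\subset\ol E$.
\end{prop}

\begin{proof}
Suppose that they are dependent. Then $\Def(E/K)$ is a factor of $K$ other than
$\C$, so $K$ is algebraic over it. Lemma \ref{jets}, with the roles of the two
fields exchanged, gives
\begin{equation}
\label{absorb}
h(FK)=h(F)\quad\text{for every periodic }F\supset E .
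\end{equation}

Among all dependent pairs consisting of a copy of $K$ and a periodic field $E$,
in any $\Omega$, choose one for which $e=\trdeg(KE/E)$ is largest. We must show
that $e=0$. We may replace $E$ by $\Def(K/E)$, which does not change the locus.
Enlarge $\Omega$ by a copy $E'$ of $E$ over $K$, algebraically independent from
$E$ over $K$. Enlarge it again by a copy $K'=\C(x')$ of $K$ over $E'$,
algebraically independent from $EK$ over $E'$. By \eqref{absorb}, Lemma
\ref{jets}, and \eqref{absorb} again,
$$
h(EKE'K')=h(EKE')=h(EK)=h(E).
$$
Since $h(K')>0$, (D1) and (D2) show that $K'$ and $E$ are dependent. So the
locus of $x'$ over $E$ has dimension at most $e$.

On the other hand, the locus of $x'$ over $EKE'$ is its locus over $E'$, which
has dimension $e$ and field of definition $E'$. These loci therefore all agree,
and $E'\subset\ol E$. As $E$ and $E'$ are algebraically independent over $K$,
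we get $E'\subset\ol K$ and hence $E\subset\ol K$. Thus $E\ne\C$ is a factor of
the simple field $K$, and $e=0$.
\end{proof}

\begin{prop}
\label{product}
Let $K$ be simple, and let $E$ be periodic and independent of $K$. Then
$\widehat{KE}=\hat K\hat E$.
\end{prop}

\begin{proof}
Let $L$ be a cover of $KE$. We must show that $L\subset\hat K\hat E$. The field
$L\ol E$ is a finite extension of $K\ol E$, the function field of $X_{\ol E}$.
The prime divisors of $X_{\ol E}$ that are not defined over $\C$ correspond to
the height one primes of $K\otimes_\C\ol E$, so $\sigma$ permutes them.
Finitely many of them ramify in $L\ol E$. If there is one, then a power of
$\sigma$ acts on its residue field. This field contains $K$ and $E$, and in it
$\trdeg(KE/E)=\dim X-1$. Since $\dim X\ge2$, this contradicts Proposition
\ref{minimal}.

So $L\ol E$ is \'etale over $U_{\ol E}$ for some non-empty open $U\subset X$. In
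characteristic zero, the \'etale fundamental group is invariant under extension
of algebraically closed fields \cite[XIII.4.6]{SGA}. Hence $L\ol E=K'\ol E$ for
a finite extension $K'$ of $K$. The field $K'=L\ol E\cap\ol K$ is periodic.
Finally, $LK'$ lies between $K'E$ and $K'\ol E$, so it equals $K'E'$, where
$E'=LK'\cap\ol E$ is a cover of $E$.
\end{proof}

Next we dispose of the exceptional maps.

\begin{lem}
\label{affine}
Let $a_i:G_i\to G_i$ be simple affine maps. Every periodic subvariety of
$\prod G_i$ is a translate of a subgroup. Moreover, a simple map with an affine
factor is exceptional.
\end{lem}

\begin{proof}
Let $\alpha_i$ be the linear part of $a_i$. On $G_i/(\alpha_i^m-1)G_i$ the map
$a_i^m$ is a translation, so $h=0$ there. By simplicity this quotient is a
point. Thus the linear part $\alpha$ of $a=\prod a_i$ has $\alpha^m-1$
surjective for all $m\ge1$. The same is then true on any quotient $G/H$ to
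which $a^m$ descends, so $a^m$ has finitely many fixed points there. The first
assertion now follows from Lemma \ref{coset}.

In particular, a periodic hypersurface in $G_i$ would yield a one-dimensional
factor $G_i/H$, so there is none. As $a_i$ is biregular, the branch divisor of
any cover of $a_i$ has periodic components, and so is empty. Every cover is
therefore an isogeny from a torus or an abelian variety, and the lifts to it
are biregular. If a simple field $K$ has an affine factor $\C(G)$, then
$K\cdot\C(G)$ is a cover of both fields. This proves the second assertion.
\end{proof}

By Theorem \ref{dichotomy}, an admissible simple map is thus either exceptional
or has a universal cover, and not both. The next result says that for a
non-exceptional map, an invariant algebraic family of birational maps must be
constant.

\begin{prop}
\label{rigid}
Let $f:X\rat X$ and $f':X'\rat X'$ be simple, and let
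$u:X_\Omega\rat X'_\Omega$ be a birational map with
$u^\sigma=f'\circ u\circ f^{-1}$. If $u$ is not defined over $\C$, then $f$ is
exceptional.
\end{prop}

\begin{proof}
Let $n=\dim X$, and let $D=D_u$ be the field of definition of the graph of $u$.
It is periodic. We first show that $D\ne\C$ implies $\trdeg D=n$.

Enlarge $\Omega$ by points $x_1,x_2,\dots$ of $X$, generic and algebraically
independent over $D$, with $\sigma x_i=f(x_i)$. Then $x_i'=u(x_i)$ satisfies
$\sigma x_i'=f'(x_i')$. The fields $K_i=\C(x_i)$ and $K_i'=\C(x'_i)$ are
simple. The locus of $(x_i,x_i')$ over $D$ is the graph of $u$, so
$D=\Def(K_iK_i'/D)$. If $K_1'$ were algebraic over $K_1$, then this graph would
equal the locus of $(x_1,x_1')$ over $\C$, and $D$ would be $\C$. So $K_1$ and
$K_1'$ are independent by Proposition \ref{minimal}. Since both lie in $DK_1$,
we get $\trdeg D\ge n$.

Put $F_N=K_1K_1'\cdots K_NK_N'$. The integers $\trdeg(DF_N/F_N)$ are
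non-increasing, so we can choose $N\ge1$ for which the $N$th and $(N+1)$st
agree. Then $(x_{N+1},x'_{N+1})$ has the same locus over $F_N$ as over $DF_N$,
namely the graph of $u$. Hence $D\subset\ol{F_N}$. Now let
$F=K_1'K_1\cdots K_N$. Lemma \ref{jets} gives $h(FD)=h(F)$. Each $K_i'$ with
$i\le N$ lies in $FD$, so by (D2) it is not independent of $F$. By Proposition
\ref{minimal}, it is algebraic over $F$. Thus $DK_1\cdots K_N\subset\ol F$,
whence $\trdeg D+Nn\le(N+1)n$. This proves that $\trdeg D=n$.

Now let $u_1,u_2,u_3$ be independent copies of $u$, and for $i\neq j$ put
$v_{ij}=u_i^{-1}\circ u_j$. Then $v_{ij}^\sigma=f\circ v_{ij}\circ f^{-1}$, so
$\trdeg D_{v_{ij}}\le n$ by what we have just shown. Any two of
$D_{u_i},D_{u_j},D_{v_{ij}}$ generate the same field, of transcendence degree
$2n$. So $D_{v_{ij}}$ has transcendence degree $n$ and is independent of each
of $D_{u_i}$ and $D_{u_j}$. It follows that $D_{v_{23}}$ is independent of
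$D_{u_1}D_{u_2}$, and hence of $D_{v_{12}}$.

The $v_{ij}$ are all conjugate under automorphisms of $\Omega$ over $\C$, so
they are generic members of a single $n$-dimensional family of birational
self-maps of $X$. Since $v_{12}\circ v_{23}=v_{13}$ and $v_{12}^{-1}=v_{21}$,
composition is a birational group law on this family. By Weil's theorem
\cite{We}, the family is birational to a connected algebraic group $G$ that
acts regularly on a model of $X$. The action is faithful, since general
members of the family are distinct maps. Conjugation by $f$ takes the generic
member $v_{12}$ to the generic member $v_{12}^\sigma$ and respects composition.
So it is an automorphism $\phi$ of $G$.

The field $\C(X)^G$ is periodic of transcendence degree less than $n$, so it is
$\C$. Hence $G$ has an open orbit. Choose a general point $x_0$ of this orbit
and write $f(x_0)=cx_0$ with $c\in G$. The generically finite map
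$\gamma\mapsto\gamma x_0$ lifts $f$ to the map $a(\gamma)=\phi(\gamma)c$ of $G$,
which is therefore simple. Every connected closed characteristic subgroup $H$
gives a factor $G/H$, so $H$ is trivial or equal to $G$. By the structure
theory of algebraic groups, $G$ is then an abelian variety, a torus, a vector
group, or semisimple. In the third case $a$ is affine linear. In the fourth,
an iterate of $a$ has the form $\gamma\mapsto b\gamma b'$. In both of these
cases $\lambda_1(a)=1$, which is impossible. So $f$ is exceptional.
\end{proof}

\begin{cor}
\label{pairwise}
Let $K_1,K_2$ be simple, and suppose that $K_1$ has a universal cover. Let $E$
be a periodic field that is independent of each of them. If
$K_1\subset\ol{K_2E}$, then $\hat K_1=\hat K_2$.
\end{cor}

\begin{proof}
The three fields are not jointly independent, so $K_2\subset\ol{K_1E}$ by
Proposition \ref{minimal}. Thus $K_1E$ and $K_2E$ have the same algebraic
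closure, and Proposition \ref{product} gives
$$
\hat K_1\hat E=\hat K_2\hat E .
$$
The left side is finitely generated over $\hat E$. Since $\hat K_2$ and
$\hat E$ are linearly disjoint over $\C$, the field $\hat K_2$ is finitely
generated too. The displayed equality is therefore a birational map
$u:\hat X_1\rat\hat X_2$, defined over $\hat E$, that takes the generic point
$\hat x_1\in\hat X_1(\Omega)$ to $\hat x_2$. Applying $\sigma$ to
$u(\hat x_1)=\hat x_2$ gives $u^\sigma=\hat f_2\circ u\circ\hat f_1^{-1}$, where
$\hat f_i^*=\sigma|\hat K_i$. Since $\hat f_1$ is not exceptional, $u$ is
defined over $\C$ by Proposition \ref{rigid}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm3}]
We have already seen that each $f_i$ is exceptional or has a universal cover.
Let $\Omega$ be an algebraic closure of $\C(Z)$, with $\sigma$ extending an
iterate of the product map. Let $K_i\subset\C(Z)$ be the function field of
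$X_i$. Partition the non-exceptional indices into classes $I_1,\dots,I_s$
according to the field $\hat K_i\subset\Omega$, and let $Z_k$ be the projection
of $Z$ to the coordinates in $I_k$. Let $J$ consist of $I_0$ and one
representative from each other class.

We claim that for each representative $i$, the field $K_i$ is independent of
the compositum of the $K_j$, $j\in J-\{i\}$. If not, then by Proposition
\ref{minimal} we have $K_i\subset\ol{K_{j_1}\cdots K_{j_t}}$ for some
$j_1,\dots,j_t\in J-\{i\}$. Take $t$ minimal, and put
$E=K_{j_2}\cdots K_{j_t}$, or $E=\C$ if $t=1$. By minimality, neither $K_i$ nor
$K_{j_1}$ is algebraic over $E$. So each is independent of $E$, and Corollary
\ref{pairwise} gives $\hat K_i=\hat K_{j_1}$. Then $j_1$ is non-exceptional and
in the same class as $i$, a contradiction.

The claim shows that $\dim Z=\sum\dim Z_k$, and so $Z=Z_0\times\dots\times Z_s$.
For $i,j\in I_k$ with $k\ge1$, the equality $\hat K_i=\hat K_j$ is a birational
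map $u_i:\hat X_j\rat\hat X_i$. It is a virtual conjugacy by Lemma
\ref{coverlem}, and these maps parametrize $Z_k$ as stated. For $i\in I_0$,
embed the function field of an affine cover $G_i$ in $\ol{K_i}$. The resulting
point of $\prod G_i(\Omega)$ has a locus over $\C$ that is periodic, again by
Lemma \ref{coverlem}, and that dominates $Z_0$. It is a translate of a subgroup
by Lemma \ref{affine}.
\end{proof}

The last result of this section reduces primitive maps to simple ones.

\begin{prop}
\label{primitive}
A primitive map with $\lambda_1>1$ has a cover that is also a cover of a product
of simple maps.
\end{prop}

\begin{proof}
Let $K_1$ be a factor of least positive dimension, and let $L$ be a Galois cover
containing it. A power of $\sigma$ commutes with $\gal(L/K)$, so the conjugates
of $K_1$ are periodic fields isomorphic to $K_1$. Their compositum $F$ is
finite over $F\cap K$, so $L$ is finite over $F$ by primitivity. On a suitable
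model of $F$, the pullbacks of ample classes from the conjugates add up to a
big and nef class. Computing degrees with this class shows that $F$ and $K_1$
have the same first dynamical degree. Hence $K_1$ is simple. By Proposition
\ref{minimal}, $F$ is finite over the compositum of any maximal independent set
of conjugates.
\end{proof}

\section{The number of invariant subvarieties}
\label{number}
In this section all maps are birational self-maps of smooth projective surfaces
with $\lambda_1>1$. They are simple and admissible, so Theorem \ref{mainthm3}
applies. To count periodic subvarieties, it remains to count virtual
conjugacies. For the centralizer of a single iterate, the following is due to
Cantat \cite{Ca2} and Blanc and Cantat \cite{BC}.

\begin{prop}
\label{centralizer}
If $f:X\rat X$ is not exceptional, then the group of virtual conjugacies from
$f$ to itself contains $f^{\Z}$ as a subgroup of finite index.
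\end{prop}

\begin{proof}
Fix an ample class $H$. By \cite{Ca2}, birational self-maps of $X$ act by
isometries on a real hyperbolic space with a base point $o$ such that
$\cosh d(o,uo)=u^*H\cdot H/H^2$. Moreover $f$ translates a unique geodesic
$\ell$ by $\log\lambda_1(f)$. A map commuting with an iterate of $f$ preserves
$\ell$ and its orientation, and so acts on $\ell$ by translation. Let $\Sigma$
be the set of virtual conjugacies for which this translation lies in
$[0,\log\lambda_1(f))$. It meets every coset of $f^\Z$ and is stable under
conjugation by $f$. We must show that it is finite.

For $u\in\Sigma$ we have $d(o,uo)\le2d(o,\ell)+\log\lambda_1(f)$. So the graphs
of the elements of $\Sigma$ lie in finitely many components of the Chow variety
of $X\times X$. Let $Y$ be a component of maximal dimension of their Zariski
closure. Being the graph of a birational map is a constructible condition, so
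the generic point of $Y$ is a birational map $u$ defined over $\C(Y)$.
Conjugation by $f$ defines a generically injective rational map from $Y$ to the
Chow variety, and it sends a dense subset into $\Sigma$. It therefore maps $Y$
birationally onto another component of maximal dimension. The same holds for
$f^{-1}$, so conjugation by some iterate $f^m$ preserves $Y$. This gives an
automorphism $\sigma$ of $\C(Y)$ with $u^\sigma=f^m\circ u\circ f^{-m}$. By
Proposition \ref{rigid}, $Y$ is a point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Only the last sentence remains to be proved. There are finitely many partitions
of the indices. By Proposition \ref{centralizer} applied to $\hat f_i$, there
are finitely many virtual conjugacies $u_i$ from $\hat f_j$ to $\hat f_i$, up to
replacing $u_i$ by $\hat f_i^{k}\circ u_i$. This replacement moves $Z$ by
$f_i^k$ in the $i$th coordinate.
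\end{proof}

The exceptional maps really must be excluded. If $f$ is exceptional, we may
take a fixed point of its affine cover as the origin. The graphs of the
isogenies $[m]$ then project to periodic surfaces in $X\times X$ whose degrees
over the second factor are unbounded, and these degrees are unchanged by
$f^{k_1}\times f^{k_2}$.

Finally, we remove the assumption that $Z$ dominates every factor.

\begin{thm}
\label{splitthm}
Let $Z\subset X_1\times\dots\times X_r$ be any periodic subvariety, and let $I$
be the set of $i$ such that $Z$ dominates $X_i$. Then $Z=Z'\times Z''$, where
$Z'\subset\prod_{i\in I}X_i$ is as in Theorem \ref{mainthm}, and $Z''$ is a
periodic subvariety of a product of periodic points and periodic curves.
\end{thm}

\begin{proof}
Let $Z'$ and $Z''$ be the two projections of $Z$, and put $E=\C(Z'')$. On the
normalization of a periodic curve, an iterate acts by an automorphism. So on a
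product of such curves it preserves the numerical class of an ample divisor,
and $h(E)=0$.

Among the fields $K_i$, $i\in I$, let $K_1,\dots,K_t$ be a maximal independent
family. By Proposition \ref{minimal}, $\C(Z')$ is algebraic over their
compositum. Suppose that this compositum is not independent of $E$, and let $j$
be the first index for which $K_j$ is not independent of $EK_1\cdots K_{j-1}$.
Then $K_j$ is algebraic over that field, so
$$
h(K_1)+\dots+h(K_j)\le h(EK_1\cdots K_{j-1})=h(K_1)+\dots+h(K_{j-1}).
$$
This contradicts $h(K_j)>0$. Hence $\dim Z=\dim Z'+\dim Z''$.
\end{proof}

By \cite{DJS}, the normalizations $C_i$ of the curves in this theorem are
rational or elliptic. An iterate of the product map lies in the algebraic group
$\prod\mathrm{Aut}^0(C_i)$. Let $H$ be the identity component of the Zariski
closure of the subgroup that it generates. Then the lift of $Z''$ to
$\prod C_i$ is $H$-invariant, and every $H$-invariant subvariety of $\prod C_i$
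is periodic.

\begin{eg}
Let $f_1,\dots,f_r$ be H\'enon maps. By Example \ref{henon}, they are their own
universal covers and have no periodic curves in $\C^2$. So every periodic
subvariety of $(\C^2)^r$ is defined by conditions of the form $x_i=p$, with $p$
a periodic point of $f_i$, and $x_i=u(x_j)$, with $u$ a virtual conjugacy from
$f_j$ to $f_i$.
\end{eg}

\begin{thebibliography}{BFMS}
\bibitem[Bab]{Bab} A. E. Babbitt, \emph{Finitely generated pathological
extensions of difference fields}, Trans. Amer. Math. Soc. 102 (1962).
\bibitem[BS]{BS} E. Bedford and J. Smillie, \emph{Polynomial diffeomorphisms of
$\C^2$: currents, equilibrium measure and hyperbolicity}, Invent. Math. 103
(1991).
\bibitem[BMT]{BMT} J. Bell, R. Moosa and A. Topaz, \emph{Invariant
hypersurfaces}, J. Inst. Math. Jussieu 21 (2022).
\bibitem[Bir]{Bir} C. Birkar, \emph{Singularities of linear systems and
boundedness of Fano varieties}, Ann. of Math. 193 (2021).
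\bibitem[BC]{BC} J. Blanc and S. Cantat, \emph{Dynamical degrees of birational
transformations of projective surfaces}, J. Amer. Math. Soc. 29 (2016).
\bibitem[BDPP]{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell,
\emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of
negative Kodaira dimension}, J. Algebraic Geom. 22 (2013).
\bibitem[BFMS]{BFMS} L. Braun, S. Filipazzi, J. Moraga and R. Svaldi, \emph{The
Jordan property for local fundamental groups}, Geom. Topol. 26 (2022).
\bibitem[CDY]{CDY} B. Cadorel, Y. Deng and K. Yamanoi, \emph{Hyperbolicity and
fundamental groups of complex quasi-projective varieties}, arXiv:2212.12225.
\bibitem[CC]{CC} F. Campana and B. Claudon, \emph{Abelianity conjecture for
special compact K\"ahler 3-folds}, Proc. Edinb. Math. Soc. 57 (2014).
\bibitem[Ca1]{Ca1} S. Cantat, \emph{Invariant hypersurfaces of endomorphisms of
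compact complex manifolds}, Math. Res. Lett. 17 (2010).
\bibitem[Ca2]{Ca2} S. Cantat, \emph{Sur les groupes de transformations
birationnelles des surfaces}, Ann. of Math. 174 (2011).
\bibitem[CH1]{CH1} Z. Chatzidakis and E. Hrushovski, \emph{Model theory of
difference fields}, Trans. Amer. Math. Soc. 351 (1999).
\bibitem[CH2]{CH2} Z. Chatzidakis and E. Hrushovski, \emph{Difference fields and
descent in algebraic dynamics, I and II}, J. Inst. Math. Jussieu 7 (2008).
\bibitem[DJS]{DJS} J. Diller, D. Jackson and A. Sommese, \emph{Invariant curves
for birational surface maps}, Trans. Amer. Math. Soc. 359 (2007).
\bibitem[DN]{DN} T.-C. Dinh and V.-A. Nguy\^en, \emph{Comparison of dynamical
degrees for semi-conjugate meromorphic maps}, Comment. Math. Helv. 86 (2011).
\bibitem[GHS]{GHS} T. Graber, J. Harris and J. Starr, \emph{Families of
rationally connected varieties}, J. Amer. Math. Soc. 16 (2003).
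\bibitem[GKP]{GKP} D. Greb, S. Kebekus and T. Peternell, \emph{\'Etale
fundamental groups of Kawamata log terminal spaces, flat sheaves, and quotients
of abelian varieties}, Duke Math. J. 165 (2016).
\bibitem[SGA]{SGA} A. Grothendieck, \emph{Rev\^etements \'etales et groupe
fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.
\bibitem[Hr]{Hr} E. Hrushovski, \emph{The Manin--Mumford conjecture and the
model theory of difference fields}, Ann. Pure Appl. Logic 112 (2001).
\bibitem[Ii1]{Ii1} S. Iitaka, \emph{Logarithmic forms of algebraic varieties},
J. Fac. Sci. Univ. Tokyo 23 (1976).
\bibitem[Ii2]{Ii2} S. Iitaka, \emph{Algebraic geometry}, Graduate Texts in Math.
76, Springer, 1982.
\bibitem[JL]{JL} T. Jiang and J. Li, \emph{Virtual two-step nilpotency of the
fundamental groups of special quasi-K\"ahler manifolds}, arXiv:2611.14283.
\bibitem[KMM]{KMM} S. Keel, K. Matsuki and J. McKernan, \emph{Log abundance
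theorem for threefolds}, Duke Math. J. 75 (1994); corrections, 122 (2004).
\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Rational curves on algebraic varieties},
Springer, 1996.
\bibitem[MS]{MS} A. Medvedev and T. Scanlon, \emph{Invariant varieties for
polynomial dynamical systems}, Ann. of Math. 179 (2014).
\bibitem[NZ]{NZ} N. Nakayama and D.-Q. Zhang, \emph{Building blocks of \'etale
endomorphisms of complex projective manifolds}, Proc. Lond. Math. Soc. 99
(2009).
\bibitem[NS]{NS} Y. Namikawa and J. Steenbrink, \emph{Global smoothing of
Calabi--Yau threefolds}, Invent. Math. 122 (1995).
\bibitem[OT]{OT} K. Oguiso and T. T. Truong, \emph{Explicit examples of rational
and Calabi--Yau threefolds with primitive automorphisms of positive entropy},
J. Math. Sci. Univ. Tokyo 22 (2015).
\bibitem[OAI]{OAI} OpenAI, \emph{Log abundance in characteristic zero};
\emph{Minimal models and Mori fibre spaces for generalized log canonical
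$\Q$-pairs}; \emph{The abelianity conjecture for special compact K\"ahler
manifolds}, preprints, September 2026.
\bibitem[Pak]{Pak} F. Pakovich, \emph{Invariant curves for endomorphisms of
$\cp^1\times\cp^1$}, Math. Ann. 385 (2023).
\bibitem[PZ]{PZ} A. Pillay and M. Ziegler, \emph{Jet spaces of varieties over
differential and difference fields}, Selecta Math. 9 (2003).
\bibitem[PR]{PR} R. Pink and D. Roessler, \emph{On $\psi$-invariant subvarieties
of semiabelian varieties and the Manin--Mumford conjecture}, J. Algebraic Geom.
13 (2004).
\bibitem[PS1]{PS1} Yu. Prokhorov and C. Shramov, \emph{Jordan property for
Cremona groups}, Amer. J. Math. 138 (2016).
\bibitem[PS2]{PS2} Yu. Prokhorov and C. Shramov, \emph{Jordan property for
groups of birational selfmaps}, Compos. Math. 150 (2014).
\bibitem[Ue]{Ue} K. Ueno, \emph{Classification theory of algebraic varieties and
compact complex spaces}, Lecture Notes in Math. 439, Springer, 1975.
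\bibitem[We]{We} A. Weil, \emph{On algebraic groups of transformations}, Amer.
J. Math. 77 (1955).
\bibitem[Xie]{Xie} J. Xie, \emph{Algebraicity criteria, invariant subvarieties
and transcendence problems from arithmetic dynamics}, arXiv:2202.09032.
\end{thebibliography}
\end{document}
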